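\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Constant Guarantees for Deterministic\\ Impartial Selection with Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A mechanism that selects up to $k$ of $n$ agents from their mutual nominations is impartial if no agent can affect whether they are selected. It is $\alpha$-optimal if the selected agents always have at least $\alpha$ times the total score of the best $k$. For deterministic mechanisms and unrestricted $n$, the best known guarantee is $1/k$ for unweighted nominations (Bjelde, Fischer, and Klimm, 2017). For weighted nominations it is of order $k/n$ and requires $k\geq 2\sqrt n$ (Cembrano, Griesbach, and Stahlberg, 2023). We show that the guarantee need not vanish with either parameter: there is a deterministic impartial mechanism with an absolute constant guarantee for all $k\geq2$, all $n$, and arbitrary weights. For $k=1$ this is known to be impossible. For large $k$ we obtain $(1/2-5k^{-1/4})$-optimality, again for all $n$. The constant guarantee extends to scores that are subadditive in the set of nominators. It also gives a deterministic truthful constant-factor auction of $k\geq 2$ identical items to unit-demand bidders with subadditive interdependent values, without a single-crossing condition. For subadditive scores we show that no mechanism is better than $1/2$-optimal for all $n$.
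\end{abstract}

\section{Introduction}

From 1707 until 1963 the peers of Scotland were represented in the House of Lords by sixteen of their number, whom they elected themselves. Many bodies still fill their committees in this way, and similar procedures are used when applicants for grants score each other's proposals. In all of these cases the voters are also the candidates. Someone who expects to finish close to the last available place thus has a reason to withhold support from a deserving rival.

A selection mechanism is called \emph{impartial} if it removes this reason, in that no agent's report has any effect on whether that agent is selected \citep{holzman,alon}. It is called \emph{$\alpha$-optimal} if the total score of the selected agents is always at least $\alpha$ times that of the best $k$ agents, where $k$ is the number of places. Randomized mechanisms can be impartial and $\alpha$-optimal for a constant $\alpha$. Their guarantees hold only in expectation, however, and an institution may be unwilling or unable to decide by lot.

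Much less is known about deterministic mechanisms. If exactly $k<n$ agents must be selected, no positive guarantee is possible \citep{alon}. \citet{bjelde} discovered that this changes when places may be left empty. For unweighted nominations they gave a $1/2$-optimal mechanism for $k=2$, and for larger $k$ they placed the best guarantee between $1/k$ and $1-1/k$. \citet{cgs} allowed nominations to carry arbitrary weights and obtained a guarantee of order $k/n$ for $k\geq2\sqrt n$. They named the remaining gap as a central challenge. In particular, these results leave open whether a guarantee independent of $n$ and $k$ is possible, even without weights. With weights, they leave open whether any fixed $k$ admits a guarantee independent of $n$.

\subsection{Our Contribution}

We answer both questions affirmatively. For every $k\geq2$ and every $n$ there is a deterministic impartial mechanism that is $1/120$-optimal for arbitrary weights. As no positive guarantee is possible for $k=1$ \citep{cfhk}, this determines the best guarantee for every $k$ up to a constant factor. The result holds more generally when the score of an agent is a monotone subadditive function of the set of agents whose reports are counted.

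For larger $k$ the constant improves. With weights we achieve $\lfloor k/6\rfloor/(2k)$ and $1/2-5k^{-1/4}$, and without weights also $\lfloor k/4\rfloor/k$. We do not determine the best constant. For weighted or unweighted nominations and large $k$ it lies between $1/2-o(1)$ and $1-1/k$. For subadditive scores we prove that it is at most $1/2$.

Our mechanisms remain monotone when an agent's report may raise their own score. They can therefore be used to auction $k$ identical items to bidders with interdependent values. For valuations that are submodular over signals, \citet{sos} gave a randomized $4$-approximation and showed that no deterministic mechanism has a bounded ratio for one item. We show that this impossibility disappears as soon as there are two items, and that a ratio of $4+o(1)$ can be achieved deterministically as $k$ grows.

Like \citet{cfk}, we combine features of the permutation mechanism and plurality with runner-up. The former scans the agents in order and evaluates each by the nominations from the left. The latter admits every agent who would win if their own nominations were deleted. \citeauthor{cfk} refine the runner-up rule by a test for a gap in the scores, pair each order with its reverse, and randomize between the result and the permutation mechanism. We compose the two rules instead of randomizing between them. A scan in each direction assigns ranks that are \emph{distinct}, and such that an agent's rank does not depend on their own nominations. A runner-up test then admits the agents whose rank would suffice if their nominations were deleted. Distinctness limits the number of admitted agents just below the cutoff. An agent who is separated from the cutoff by a gap is admitted only if they supply a substantial part of the leaders' scores, and few agents can do so. Sections~\ref{sec:two} and~\ref{sec:many} carry out this plan for $k=2$ and for large $k$.

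\subsection{Related Work}

The permutation mechanism is due to \citet{fk}, and was analyzed further by \citet{bousquet} and \citet{cfk}. \citet{bjelde} made it deterministic by running it along a fixed order and its reverse. We use both this device and the rule of \citeauthor{fk} that a challenger is evaluated without the nominations of the current leader. Plurality with runner-up was introduced by \citet{tamura}. Mechanisms that select a variable number of agents were also studied by \citet{corr}, and additive guarantees by \citet{ccp} and \citet{cfhk}. \citet{ckm} considered weighted nominations under combinatorial constraints and gave a randomized $1/4$-optimal mechanism for general independence systems.

In auctions with interdependent values, truthfulness is equivalent to monotonicity of each bidder's allocation in their own signal \citep{rtc}. For one item, the randomized ratio of \citet{sos} was improved to $3.315$ by \citet{lsz}. \citet{amer} achieved a ratio of $2$ for binary signals by randomizing between at most two bidders. \citet{feldman} recently studied universally truthful mechanisms for one item, and deterministic ones under approximate single-crossing. \citet{egz} and \citet{efgmm,efmm} developed randomized mechanisms for valuation functions that are private. From this line of work we take the rounding of values to geometric scales, the comparison of a bidder with values from which that bidder's signal has been removed, and the use of inequality~\eqref{eq:selfbounding} below to count bidders who pass such a comparison. The rule that makes ranks distinct in Section~\ref{sec:many} is the parking process of \citet{konheim}.

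\section{Preliminaries}

Let $N=\{1,\dots,n\}$ be the set of agents. Each agent $i$ sends a report $s_i$ from a set that contains a null report $0$. Each agent $j$ has a \emph{score} $v_j(s)\geq0$, which is a known function of the profile $s=(s_1,\dots,s_n)$. Given $s$ and $A\subseteq N\setminus\{j\}$, we write $f_j(A)$ for the score of $j$ after all reports outside $A\cup\{j\}$ have been replaced by $0$. Thus $v_j=f_j(N\setminus\{j\})$, where we omit $s$ when it is clear. We assume throughout that $f_j(A)\leq f_j(B)$ whenever $A\subseteq B$. Note that
\begin{equation}\label{eq:independent}
 f_j(A)\text{ does not depend on $s_i$ if }i\notin A\cup\{j\}.
\end{equation}

Scores are \emph{subadditive} if $f_j(A\cup B)\leq f_j(A)+f_j(B)$, and \emph{submodular} if $f_j(A\cup B)+f_j(A\cap B)\leq f_j(A)+f_j(B)$, for all $s$, $j$, $A$, and $B$. They are \emph{weighted} if $s_i$ is a vector of weights $w_{ij}\geq0$ for $j\neq i$ and $v_j=\sum_{i\neq j}w_{ij}$, and \emph{unweighted} if in addition $w_{ij}\in\{0,1\}$. Each of these four classes contains the next. Submodular scores satisfy
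\begin{equation}\label{eq:selfbounding}
 \sum_{i\in A}\bigl(f_j(A)-f_j(A\setminus\{i\})\bigr)\leq f_j(A).
\end{equation}
Indeed, if the elements of $A$ are added one at a time, the term for $i$ is at most the increase in $f_j$ when $i$ is added.

A \emph{$k$-selection mechanism} maps each profile $s$ to a set $X(s)\subseteq N$ with $|X(s)|\leq k$. Mechanisms are deterministic unless stated otherwise. Let $\OPT_k(s)$ be the largest total score of a set of at most $k$ agents. A mechanism is \emph{$\alpha$-optimal} if $\sum_{j\in X(s)}v_j(s)\geq\alpha\cdot\OPT_k(s)$ for all $s$. It is \emph{impartial} if, for every $i$, whether $i\in X(s)$ does not depend on $s_i$.

To treat selection and auctions together, say that $s'$ is an \emph{improvement for $i$} over $s$ if the two profiles differ only in the report of $i$, and $f_i(A)$ is at least as large under $s'$ as under $s$ for every $A$. A mechanism is \emph{monotone} if $i\in X(s)$ implies $i\in X(s')$ for every such improvement. If no agent's score depends on their own report, as is the case for weighted scores, then every change of $s_i$ is an improvement for $i$. Monotone mechanisms are then impartial.

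We scan the agents in two directions, which we index by the parity of an integer $t$. The set of agents who precede $j$ in direction $t$ is
\[
 L_j^t=\begin{cases}\{1,\dots,j-1\}&\text{if $t$ is even,}\\ \{j+1,\dots,n\}&\text{if $t$ is odd.}\end{cases}
\]
For subadditive scores and every $t$,
\begin{equation}\label{eq:split}
 v_j\leq f_j(L_j^t)+f_j(L_j^{t+1}),
\end{equation}
with equality for weighted scores. Our mechanisms evaluate $f_j$ only on sets of size at most one and on sets obtained from $L_j^t$ by removing at most three agents. They thus need polynomially many evaluations.

\section{Two Places Suffice for Arbitrary Weights}\label{sec:two}

The bidirectional permutation mechanism has no positive guarantee for weighted scores. To see this, let $n=5$, $w_{12}=w_{54}=1$, and $w_{23}=w_{43}=W$ for large $W$, with all other weights zero. When the two scans reach agent $3$, their leaders are agents $2$ and $4$. Each scan ignores the nominations of its leader, so neither selects agent $3$. Admitting agent $3$ as well would require a third place. We show that the two scans can instead share two places.

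\begin{theorem}\label{thm:two}
For subadditive scores, there is a monotone $2$-selection mechanism that selects an agent with score at least $\frac1{24}\max_{j}v_j$ whenever this maximum is positive.
\end{theorem}

The \emph{ticket mechanism} is given as Algorithm~\ref{alg:ticket}. It issues tickets $(j,r)$, consisting of an agent $j$ and a rank $r\in\ZZ$. The ranks $2t$ and $2t+1$ belong to the scan in direction $t$, so pairs of ranks alternate between the two scans. An even rank can be earned through a single nominator, who may be the leader. An odd rank can be earned through all predecessors except the holders of the two next lower ranks of the same scan. Each ticket then undergoes a test that disregards the report of its holder.

\begin{algorithm}[t]
\SetAlgoNoLine
\DontPrintSemicolon
\KwIn{profile $s$}
\KwOut{set of at most two agents}
\For{$e\in\{0,1\}$}{
 \For{$j=1,\dots,n$ if $e=0$, and $j=n,\dots,1$ if $e=1$}{
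  for every integer $t\equiv e\pmod 2$:\;
  \quad let $C_j^t$ be the set of agents in $L_j^t$ with a ticket of rank $2t-3$ or $2t$\;
  \quad $j$ \emph{qualifies for $2t$} if $f_j(A)\geq2^t$ for some $A\subseteq L_j^t$ with $|A|\leq1$\;
  \quad $j$ \emph{qualifies for $2t+1$} if $f_j(L_j^t\setminus C_j^t)\geq4\cdot2^t$\;
  \If{$j$ qualifies in this scan for a rank above all ranks issued in this scan}{
   issue the ticket $(j,r)$, where $r$ is the largest such rank\;
  }
 }
}
\Return the agents who hold a valid ticket
\caption{Ticket mechanism}\label{alg:ticket}
\end{algorithm}

Specifically, a ticket $(i,r)$ is \emph{void} if one of the following holds for some agent $j\neq i$ and some $t\in\ZZ$, and it is \emph{valid} otherwise:
\begin{enumerate}[label=(V\arabic*),leftmargin=3.5em]
\item\label{v1} $r<2t$, and $f_j(A)\geq2^t$ for some $A\subseteq L_j^t\setminus\{i\}$ with $|A|\leq1$;
\item\label{v2} $r<2t-3$, and $f_j(L_j^t\setminus\{i\})\geq3\cdot2^t$;
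\item\label{v3} $r<2t+1$, the ticket was issued in direction $t$, $i\in L_j^t$, and $f_j\bigl(L_j^t\setminus(C_i^t\cup\{i\})\bigr)\geq4\cdot2^t$.
\end{enumerate}
Conditions \ref{v1} and \ref{v2} range over both directions and provide the link between the scans.

The ranks for which an agent qualifies are bounded from above, so the mechanism is well defined. Within a scan, each agent receives at most one ticket and the ranks issued strictly increase. All tickets therefore have distinct ranks, and $|C_j^t|\leq2$. The rank $2t-3=2(t-2)+1$ belongs to the same scan as $2t$ and $2t+1$.

Theorem~\ref{thm:two} rests on three lemmas, which concern incentives, the number of selected agents, and their scores.

\begin{lemma}\label{lem:two-monotone}
The ticket mechanism is monotone.
\end{lemma}
\begin{proof}
Let $(i,r)$ be a valid ticket under $s$, and let $s'$ be an improvement for $i$. Consider the scan that issued the ticket. By \eqref{eq:independent} it proceeds identically under $s$ and $s'$ until it reaches $i$. In particular, its sets $C_i^t$ are unchanged. Agent $i$ therefore still qualifies for $r$ and receives a ticket $(i,r')$ with $r'\geq r$. Again by \eqref{eq:independent}, the values of $f_j$ in \ref{v1}--\ref{v3} are unchanged. If some $j$ and $t$ made $(i,r')$ void under $s'$, they would thus make $(i,r)$ void under $s$.
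\end{proof}

\begin{lemma}\label{lem:two-size}
For subadditive scores, at most two agents hold a valid ticket.
\end{lemma}
\begin{proof}
We first observe that, for every $t$,
\begin{equation}\label{eq:handover}
 \text{if a ticket of rank $2t+1$ is issued, then no ticket of rank $2t-3$ or $2t$ is valid.}
\end{equation}
Indeed, let $j$ hold rank $2t+1$ and let $i$ hold rank $2t-3$ or $2t$. The two tickets come from the same scan, so $i\in L_j^t$ and $C_i^t\cup\{i\}\subseteq C_j^t$. Then
\[
 f_j\bigl(L_j^t\setminus(C_i^t\cup\{i\})\bigr)\geq f_j(L_j^t\setminus C_j^t)\geq4\cdot2^t,
\]
and the ticket of $i$ is void by \ref{v3}.

Now suppose that three distinct agents hold valid tickets $(x,a)$, $(y,b)$, and $(z,c)$, where $a<b<c$. If $c=2t$, then $f_z(A)\geq2^t$ for some $A\subseteq L_z^t$ with $|A|\leq1$. One of $x$ and $y$ is not in $A$, and the ticket of that agent is void by \ref{v1}.

Hence $c=2t+1$ for some $t$, and $b<2t$ by \eqref{eq:handover}. We claim that
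\[
 f_z(L_z^t\setminus\{x\})\geq3\cdot2^t.
\]
Since $z$ qualifies for $2t+1$, we have $f_z(L_z^t)\geq4\cdot2^t$, which proves the claim if $x\notin L_z^t$. If $x\in L_z^t$, then $f_z(\{x\})<2^t$, as otherwise $(y,b)$ would be void by \ref{v1}. The claim then follows from subadditivity.

As $(x,a)$ is not void by \ref{v2}, the claim implies $a\geq2t-3$. By \eqref{eq:handover} we also have $a\neq2t-3$. Together with $a<b<2t$, this leaves only
\[
 a=2(t-1)\quad\text{and}\quad b=2(t-1)+1,
\]
which contradicts \eqref{eq:handover} for $t-1$.
\end{proof}

\begin{lemma}\label{lem:two-score}
Let scores be subadditive and $\max_jv_j>0$. Then some ticket is issued, the ticket $(z,c)$ of highest rank is valid, and $v_z\geq\frac1{24}\max_jv_j$.
\end{lemma}
\begin{proof}
By subadditivity, $f_j(A)>0$ for some $j$ and some $A$ with $|A|\leq1$. Agent $j$ qualifies for some rank, so a ticket is issued. Whenever an agent qualifies for a rank, a ticket of at least that rank is issued at that point or has been issued before. No agent therefore qualifies for a rank above $c$.

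Let $t\equiv t'\pmod2$ with $2t+1>c$ and $2t'>c$. As no agent qualifies for $2t+1$ or $2t'$, subadditivity and $|C_j^t|\leq 2$ give
\begin{equation}\label{eq:cap}
 f_j(L_j^t)\leq f_j(L_j^t\setminus C_j^t)+\sum_{i\in C_j^t}f_j(\{i\})<4\cdot2^t+2\cdot2^{t'}
 \qquad\text{for all }j\in N.
\end{equation}

We now check that $(z,c)$ is valid. Under \ref{v1}, agent $j$ would qualify for $2t>c$. If $2t-3>c$, then \eqref{eq:cap} for the pair $(t-2,t)$ gives $f_j(L_j^t)<3\cdot2^t$, which excludes \ref{v2}. For \ref{v3}, note that the scan that issued $(z,c)$ issues no further ticket. Thus $C_j^t\subseteq C_z^t\cup\{z\}$ for every $j$ after $z$ in that scan, and under \ref{v3} agent $j$ would qualify for $2t+1>c$.

Finally we compare scores. If $c=2u$, then $v_z\geq2^u$. Applying \eqref{eq:cap} to the pairs $(u,u+2)$ and $(u+1,u+1)$, and using \eqref{eq:split}, we obtain for every $j$ that
\[
 v_j<12\cdot2^u+12\cdot2^u\leq24v_z.
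\]
If $c=2u+1$, then $v_z\geq4\cdot2^u$. The pairs $(u+1,u+1)$ and $(u+2,u+2)$ give $v_j<12\cdot2^u+24\cdot2^u\leq9v_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The ticket mechanism is monotone by Lemma~\ref{lem:two-monotone}, selects at most two agents by Lemma~\ref{lem:two-size}, and has the stated guarantee by Lemma~\ref{lem:two-score}.
\end{proof}

\section{The Guarantee Need Not Vanish as $k$ Grows}\label{sec:many}

With $k$ places, Theorem~\ref{thm:two} only gives a guarantee of $1/(24k)$. We now remove the dependence on $k$.

\begin{theorem}\label{thm:many}
For all $n$ and $k$, and in each of the following cases, there is a monotone and $\alpha$-optimal $k$-selection mechanism:
\begin{enumerate}[label=(\roman*)]
\item\label{it:unweighted} $\alpha=\lfloor k/4\rfloor/k$ for unweighted scores;
\item\label{it:subadditive} $\alpha=\lfloor k/6\rfloor/(2k)$ for weighted scores, and half of this for subadditive scores;
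\item\label{it:large} $\alpha=1/2-5k^{-1/4}$ for weighted scores, and half of this for submodular scores.
\end{enumerate}
\end{theorem}

For $k\geq6$ we have $\lfloor k/6\rfloor\geq k/11$, so \ref{it:subadditive} gives at least $1/44$ for subadditive scores. For $2\leq k\leq5$, Theorem~\ref{thm:two} gives at least $1/120$. This proves our main result.

\begin{corollary}\label{cor:main}
For all $n$, all $k\geq2$, and subadditive scores, there is a deterministic monotone $k$-selection mechanism that is $1/120$-optimal. It is impartial if no agent's score depends on their own report, and in particular for weighted scores.
\end{corollary}

In an auction with interdependent values, $s_i\geq0$ is a private real signal, and $v_i(s)$ is the value of bidder $i$ for one of $k$ identical items. The functions $v_i$ are public and non-decreasing in all signals. If they are submodular over signals in the sense of \citet{sos}, then scores are submodular in our sense.

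\begin{corollary}
For $k\geq2$ items and subadditive interdependent values, there is a deterministic, ex-post incentive compatible and individually rational auction that obtains at least $1/120$ of the optimal welfare. For values that are submodular over signals, there is one that obtains a fraction $1/4-O(k^{-1/4})$.
\end{corollary}
\begin{proof}
Raising $s_i$ is an improvement for $i$. Under a monotone mechanism and for fixed $s_{-i}$, the set $U$ of signals with which $i$ wins is thus closed upward. Charge $\inf_{x\in U}v_i(x,s_{-i})$ if $i$ wins and nothing otherwise. This price does not depend on $s_i$. It is at most $v_i(s)$ if $s_i\in U$ and at least $v_i(s)$ if $s_i\notin U$. Truthful reporting is therefore optimal and yields non-negative utility. The welfare bounds are those of Corollary~\ref{cor:main} and Theorem~\ref{thm:many}\ref{it:large}.
\end{proof}

A natural attempt at Theorem~\ref{thm:many} is to select every agent who would be among the best $m$ if their own report were deleted. When many scores are almost tied, however, very small weights allow all of these agents to pass the test. We therefore first spread the agents over the rungs of a ladder, one agent per rung, so that an agent far below the cutoff needs a large influence to pass.

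The \emph{ladder mechanism}, given as Algorithm~\ref{alg:ladder}, has as parameters a direction $t$, an integer $m\geq1$, and a non-decreasing function $h:\RR_{\geq0}\to\ZZ\cup\{-\infty\}$. The \emph{height} of agent $j$, and the height of $j$ without agent $i\neq j$, are
\[
 h_j=h\bigl(f_j(L_j^t)\bigr)\qquad\text{and}\qquad h_j^{-i}=h\bigl(f_j(L_j^t\setminus\{i\})\bigr).
\]
Clearly $h_j^{-i}\leq h_j$. For $x\in\ZZ$, a set $J\subseteq N$ \emph{fits above $x$} if there is an injection $\varphi:J\to\ZZ$ with $x<\varphi(j)\leq h_j$ for all $j\in J$. Let $\nu(x)$ be the largest size of such a set. Define $\nu^{-i}(x)$ in the same way for sets $J\subseteq N\setminus\{i\}$ and the heights $h_j^{-i}$. Both functions are non-increasing in $x$, and $\nu^{-i}(x)\leq\nu(x)$.

\begin{algorithm}[t]
\SetAlgoNoLine
\DontPrintSemicolon
\KwIn{profile $s$; parameters $t$, $m$, and $h$}
\KwOut{set $X_t\subseteq N$}
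\For{$j=1,\dots,n$ if $t$ is even, and $j=n,\dots,1$ if $t$ is odd}{
 \If{$h_j>-\infty$}{
  place $j$ on rung $p_j$, the largest integer $p\leq h_j$ on which no agent has been placed\;
 }
}
\Return the set $X_t$ of placed agents $i$ with $\nu^{-i}(p_i)<m$
\caption{Ladder mechanism}\label{alg:ladder}
\end{algorithm}

We begin with a standard property of greedy placement. Applied to the heights $h_j^{-i}$, it also shows how to compute $\nu^{-i}$.

\begin{lemma}\label{lem:greedy}
For every $x\in\ZZ$, exactly $\nu(x)$ agents are placed on rungs above $x$.
\end{lemma}
\begin{proof}
The agents placed above $x$ fit above $x$, so there are at most $\nu(x)$ of them. Let $y$ be the lowest rung above $x$ that remains empty. All rungs strictly between $x$ and $y$ are occupied. Every agent with $h_j\geq y$ is placed above $y$, because $y$ was available to that agent. At least $(y-x-1)+|\{j:h_j\geq y\}|$ agents are thus placed above $x$. No larger set fits above $x$, since a set that fits has at most $y-x-1$ members of height less than $y$.
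\end{proof}

Let $h_{(1)}\geq\dots\geq h_{(n)}$ be the heights in sorted order.

\begin{lemma}\label{lem:ladder-score}
The ladder mechanism is monotone. Moreover, $X_t$ contains distinct agents $j_r$, one for each $r\leq\min\{m,n\}$ with $h_{(r)}>-\infty$, such that $h_{j_r}\geq h_{(r)}-m+1$.
\end{lemma}
\begin{proof}
By \eqref{eq:independent}, an improvement for $i$ changes neither the function $\nu^{-i}$ nor the rungs of the agents before $i$. It does not decrease $h_i$, and hence does not decrease $p_i$. Monotonicity follows because $\nu^{-i}$ is non-increasing.

The $r$ agents of greatest height fit above $h_{(r)}-r$. By Lemma~\ref{lem:greedy}, at least $r$ agents are placed above this rung. The agent $j_r$ on the $r$th highest occupied rung thus satisfies $h_{j_r}\geq p_{j_r}\geq h_{(r)}-r+1$. By the same lemma, $\nu^{-j_r}(p_{j_r})\leq\nu(p_{j_r})=r-1<m$, so $j_r\in X_t$.
\end{proof}

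The next lemma bounds the number of additional agents who pass the test. For an integer $d\geq0$, call $i\neq j$ a \emph{$d$-sponsor} of a placed agent $j$ if $h_j^{-i}<h_j-d$.

\begin{lemma}\label{lem:ladder-size}
Let $b,d\geq0$ be integers, and suppose that every placed agent has at most $\gamma$ $d$-sponsors. Then
\[
 |X_t|\leq m+b+d+\gamma\,\frac{m+b}{b+1}.
\]
\end{lemma}
\begin{proof}
We may assume that more than $m+b$ agents are placed. Let $H$ be the set of the $m+b$ agents on the highest rungs, and let $x=\min_{j\in H}p_j$. At most $m+b+d$ agents are placed on rung $x-d$ or higher.

Consider $i\in X_t$ with $p_i<x-d$, and note that $i\notin H$. Let $J$ be the set of agents in $H$ of whom $i$ is not a $d$-sponsor. For $j\in J$,
\[
 p_i<x-d\leq p_j-d\leq h_j-d\leq h_j^{-i}.
\]
The injection $j\mapsto p_j-d$ therefore shows that $|J|\leq\nu^{-i}(p_i)\leq m-1$. Thus $i$ is a $d$-sponsor of at least $b+1$ agents in $H$. There are at most $\gamma(m+b)$ pairs of an agent in $H$ and one of their $d$-sponsors, so there are at most $\gamma(m+b)/(b+1)$ such agents $i$.
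\end{proof}

It remains to combine the two directions and choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:many}]
We may assume that $\alpha>0$. In all cases we select $X_0\cup X_1$, using the same $m$ and $h$ in both directions. This rule is monotone by Lemma~\ref{lem:ladder-score}.

Let $\ell_j^t=f_j(L_j^t)$, and let $\ell^t_{(1)}\geq\ell^t_{(2)}\geq\dots$ be these numbers in sorted order, followed by zeros. We will choose the parameters so that, for some $\beta>0$ and both $t\in\{0,1\}$,
\begin{equation}\label{eq:goal}
 |X_t|\leq k/2\qquad\text{and}\qquad\sum_{j\in X_t}\ell_j^t\geq\beta\sum_{r=1}^m\ell^t_{(r)}.
\end{equation}
Then at most $k$ agents are selected. Since $m\leq k$ in all cases, \eqref{eq:split} gives
\[
 \sum_{j\in X_0}\ell_j^0+\sum_{j\in X_1}\ell_j^1
 \geq\frac{\beta m}{k}\sum_{r=1}^k\bigl(\ell^0_{(r)}+\ell^1_{(r)}\bigr)
 \geq\frac{\beta m}{k}\OPT_k.
\]
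For weighted scores $v_j=\ell_j^0+\ell_j^1$, so the left-hand side is at most the total score of $X_0\cup X_1$. In general $v_j\geq\max\{\ell_j^0,\ell_j^1\}$, so it is at most twice that score. The mechanism is thus $(\beta m/k)$-optimal for weighted scores and $(\beta m/(2k))$-optimal otherwise.

For \ref{it:unweighted}, let $m=\lfloor k/4\rfloor$ and $h(x)=\lfloor mx\rfloor$. Deleting a report lowers each height by at most $m$, so there are no $m$-sponsors. Lemma~\ref{lem:ladder-size} with $b=\gamma=0$ and $d=m$ gives $|X_t|\leq2m$. By Lemma~\ref{lem:ladder-score}, $m\ell^t_{j_r}>m(\ell^t_{(r)}-1)$, and hence $\ell^t_{j_r}\geq\ell^t_{(r)}$ by integrality. Thus \eqref{eq:goal} holds with $\beta=1$.

In the other two cases we let $h(x)=\lfloor\log_qx\rfloor$ for some $q>1$, with $h(0)=-\infty$. For $r\leq m$ with $\ell^t_{(r)}>0$, Lemma~\ref{lem:ladder-score} gives
\[
 \ell^t_{j_r}\geq q^{h_{(r)}+1-m}>q^{-m}\ell^t_{(r)},
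\]
so the second part of \eqref{eq:goal} holds with $\beta=q^{-m}$. Moreover, every $d$-sponsor $i$ of $j$ belongs to $L_j^t$ and satisfies
\begin{equation}\label{eq:sponsor}
 f_j(L_j^t\setminus\{i\})<q^{h_j-d}\leq q^{-d}\ell_j^t.
\end{equation}

For \ref{it:subadditive}, let $m=d=\lfloor k/6\rfloor$, $b=m-1$, and $q=2^{1/m}$, so that $\beta=1/2$. If $j$ had two distinct $d$-sponsors $i$ and $i'$, then subadditivity and \eqref{eq:sponsor} would give
\[
 \ell_j^t\leq f_j(L_j^t\setminus\{i\})+f_j(L_j^t\setminus\{i'\})<\ell_j^t.
\]
Lemma~\ref{lem:ladder-size} thus applies with $\gamma=1$ and gives $|X_t|\leq3m-1+(2m-1)/m<3m+1$. Hence $|X_t|\leq3m\leq k/2$.

For \ref{it:large}, the assumption $\alpha>0$ means that $k>10^4$. Let $K=\lfloor k/2\rfloor$ and $\varepsilon=K^{-1/4}<1/8$, and set
\[
 b=d=\lceil\varepsilon K\rceil,\qquad m=K-4b,\qquad q=\exp(\varepsilon/K).
\]
Since $\varepsilon K\geq4$, we have $m\geq(1-5\varepsilon)K>0$. Furthermore $q^d\geq1+\varepsilon^2$, and so $1-q^{-d}\geq\varepsilon^2/2$. By \eqref{eq:sponsor}, removing a $d$-sponsor of $j$ from $L_j^t$ lowers $f_j$ by more than $\varepsilon^2\ell_j^t/2$. By \eqref{eq:selfbounding}, we may therefore take $\gamma=2/\varepsilon^2$. Using $m+b\leq K$ and $\varepsilon^{-3}=\varepsilon K\leq b$, we obtain from Lemma~\ref{lem:ladder-size} that
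\[
 |X_t|\leq m+2b+\frac2{\varepsilon^2}\cdot\frac{K}{\varepsilon K}\leq m+4b=K.
\]
Finally, $\beta\geq\exp(-\varepsilon)\geq1-\varepsilon$ and $K/k\geq(1-1/k)/2\geq(1-\varepsilon)/2$, so
\[
 \frac{\beta m}{k}\geq\frac{(1-\varepsilon)^2(1-5\varepsilon)}2\geq\frac{1-7\varepsilon}2\geq\frac12-5k^{-1/4}.
\]
The last step uses $K\geq k/3$ and $7\cdot3^{1/4}<10$.
\end{proof}

\section{An Upper Bound}

For unweighted scores, and hence for all four classes, no deterministic impartial mechanism is better than $(1-1/k)$-optimal for all $n$ \citep{bjelde}. This leaves room for guarantees that tend to $1$. For subadditive scores we can rule such guarantees out, even for randomized mechanisms. We call a randomized mechanism monotone if an improvement for $i$ never decreases the probability that $i$ is selected, and we measure its performance by the expected total score.

\begin{theorem}
For all $n>k\geq1$ there are subadditive scores, with no agent's score depending on their own report, such that every monotone and $\alpha$-optimal randomized $k$-selection mechanism satisfies
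\[
 \alpha\leq\frac12+\frac{k}{2(n-k+1)}.
\]
\end{theorem}
\begin{proof}
Let reports be $0$ or $1$. Let $v_j=2$ if at most $k-1$ agents other than $j$ report $0$, and $v_j=1$ otherwise. These scores are non-decreasing in the reports, and they are subadditive because they only take the values $1$ and $2$.

Let $x_i(Z)$ be the probability that $i$ is selected when $Z$ is the set of agents who report $0$. By monotonicity, $x_i(Z)\leq x_i(Z\setminus\{i\})$. Therefore
\[
 \sum_{|Z|=k}\sum_{i\in Z}x_i(Z)\leq\sum_{|Y|=k-1}\sum_{i\notin Y}x_i(Y)\leq k\binom n{k-1}=\frac{k^2}{n-k+1}\binom nk,
\]
and some set $Z$ of size $k$ satisfies $\sum_{i\in Z}x_i(Z)\leq k^2/(n-k+1)$. At the corresponding profile the agents in $Z$ have score $2$ and all others have score $1$. Thus $\OPT_k=2k$, while the expected total score of the selected agents is at most $k+k^2/(n-k+1)$.
\end{proof}

For subadditive scores, the best deterministic guarantee that holds for all $n$ thus lies in $[1/120,1/2]$ for every $k\geq2$. The scores in the proof are not submodular in general. We do not know whether, for weighted scores and some $k$, a deterministic impartial mechanism can improve on $1/2$ by a constant for all $n$.

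\end{document}
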